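\documentclass[runningheads]{llncs}
\usepackage{amsmath,amssymb}
\usepackage{xspace}

\newcommand{\BigO}{\mathcal{O}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\OCT}{\textsc{oct}\xspace}
\newcommand{\loct}{$\ell$-\textsc{oct}\xspace}
\newcommand{\bip}{\textsc{bip}}
\newcommand{\gtw}{\mathcal{G}_{\mathrm{tw}(w)}}
\newcommand{\biptwoct}{$(\bip\cap\gtw)$-\textsc{oct}\xspace}
\newcommand{\bipoct}{$(\bip)$-\textsc{oct}\xspace}
\newcommand{\containment}{NP~$\subseteq$~coNP$/$poly\xspace}
\newcommand{\yes}{\textsc{yes}\xspace}
\newcommand{\no}{\textsc{no}\xspace}
\DeclareMathOperator{\oct}{oct}
\DeclareMathOperator{\val}{val}

\title{Quadratic Kernels for Structural Parameterizations of Odd Cycle Transversal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Quadratic Kernels for Structural Parameterizations of OCT}
\institute{}

\begin{document}
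\maketitle

\begin{abstract}
In \textsc{Odd Cycle Transversal} (\OCT) one has to destroy all odd cycles of a graph with at most~$\ell$ vertex deletions. Jansen and Kratsch gave a kernel with~$k^{\BigO(w^3)}$ vertices for instances that come with~$k$ vertices whose removal leaves a bipartite graph of treewidth at most~$w$. We reduce this to~$\BigO(w^2k^2)$ vertices and edges. The exponent of~$k$ is optimal unless \containment.

Without any bound on the treewidth we obtain a deterministic kernel with~$\BigO(k^2)$ vertices and~$\BigO(k^3)$ edges. We also obtain a randomized kernel of total size~$k^{5/2}\log^{\BigO(1)}k$, below the cubic bound of Kratsch and Wahlstr\"om. For the parameter~$\ell$ we get a deterministic kernel with~$\BigO(\ell^2\log^2\ell)$ vertices, where the previous bound was~$\BigO(\ell^{12})$. The main tool is a tight cut-covering lemma: in every digraph with terminal sets~$S$ and~$T$, the terminals and~$|S|\cdot|T|$ further vertices contain a minimum $(A,B)$-separator for all~$A\subseteq S$ and~$B\subseteq T$.
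\end{abstract}

\section{Introduction}

An \emph{odd cycle transversal} of a graph~$G$ is a vertex set whose removal leaves a bipartite graph. We write~$\oct(G)$ for the least size of such a set. The NP-complete problem \textsc{Odd Cycle Transversal} (\OCT) is to decide whether~$\oct(G)\le\ell$. Reed, Smith and Vetta~\cite{RSV} solved it in time~$2^{\BigO(\ell)}n^{\BigO(1)}$, so its standard parameterization \loct is fixed-parameter tractable.

This paper is about how far instances of \OCT can be shrunk. A \emph{kernel} is a polynomial-time algorithm that replaces an instance of a parameterized problem by an equivalent one, with size and parameter bounded in terms of the old parameter. Jansen and Kratsch~\cite{JK} studied kernels for the following problem, in which~$\F$ is a graph class.

\begin{quote}
\textbf{$(\F)$-OCT}\\
\textbf{Input:} A graph~$G$, a set~$X\subseteq V(G)$ with~$G-X\in\F$, and an integer~$\ell$.\\
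\textbf{Parameter:} $k:=|X|$.\\
\textbf{Question:} Is~$\oct(G)\le\ell$?
\end{quote}

Let~$\bip$ be the class of bipartite graphs and~$\gtw$ the class of graphs of treewidth at most~$w$. The main theorem of~\cite{JK} is a kernel with~$k^{\BigO(w^3)}$ vertices for \biptwoct. Polynomial kernels have since been found for \bipoct and \loct, first with randomization~\cite{KW14} and recently without~\cite{KK}. We ask for the degree of the polynomial.

\textbf{Our contribution.}
We determine this degree for \biptwoct, and we lower it for the two more general problems.

\emph{Upper bounds.} We give three kernels.
\begin{itemize}
\item \biptwoct has a deterministic kernel with~$\BigO(w^2k^2)$ vertices and edges. A quadratic bound holds more generally whenever~$G-X$ is bipartite and excludes a fixed minor (Theorem~\ref{thm:tw}).
\item \bipoct has a deterministic kernel with~$\BigO(k^2)$ vertices and~$\BigO(k^3)$ edges (Theorem~\ref{thm:bip}).
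\item \bipoct has a randomized kernel with~$\BigO(k^{5/2}\log^2k)$ vertices and edges (Theorem~\ref{thm:rand}).
\end{itemize}
The last two bounds carry over to \loct with~$k=\BigO(\ell\log\ell)$ (Corollary~\ref{cor:ell}).

All three rest on a quadratic cut-covering lemma for arbitrary digraphs (Theorem~\ref{thm:cover}). We label the vertices by subspaces, and charge each vertex for the dimension that is lost between its in-neighbors and itself. The constant labeling has quadratic cost. An uncrossing argument shows that a single optimal labeling loses dimension at every nonterminal vertex of every closest minimum separator, so there are only quadratically many such vertices. The randomized kernel uses the same labeling a second time, to replace edges by a sparse system of linear equations.

\emph{Lower bounds.} By a theorem of Dell and van Melkebeek~\cite{DvM}, none of these problems has a deterministic kernel with~$\BigO(k^{2-\varepsilon})$ bits unless \containment. Thus our first kernel has the optimal exponent. A simple example shows that the cut-covering lemma is tight up to a constant factor. For \bipoct and \loct we do not reach the lower bound: a kernel of near-quadratic total size remains open.

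\textbf{Related work.}
Kratsch and Wahlstr\"om~\cite{KW14} compress \bipoct by a randomized algorithm into a matroid representation whose size is cubic in~$k$, up to logarithmic factors. We know of no earlier subcubic bound, even for compression into another language. Their later cut-covering lemma~\cite{KW20} finds~$\BigO(k^3)$ vertices that contain a minimum separator for every pair of subsets of~$k$ terminals. Koana and Kumabe~\cite{KK} derandomized this lemma and obtained a kernel with~$\BigO(\ell^{12})$ vertices and edges for \loct. Our deterministic algorithms use their approximate representation of gammoids. Quadratic bounds for preserving terminal separators were known for acyclic digraphs, by He, Li and Wahlstr\"om~\cite{HLW}, and for quasi-bipartite graphs, by Boneh and Krauthgamer~\cite{BK}.

The closest relative of our labelings is in the work of Sheng and Xiao~\cite{SX} on edge multiway cuts. They extend prescribed subspaces at the vertices, charge each edge a subspace distance, and relate the optimum to non-commutative rank. They use this in the analysis, with subspaces prescribed by one fixed cut. We prescribe a representation of a gammoid and compute one labeling that serves all cuts.

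\textbf{Organization.}
Section~\ref{sec:prelim} fixes notation and states the tools we import. The cut-covering lemma is in Section~\ref{sec:cover}, the deterministic kernels in Section~\ref{sec:kernel}, and the randomized kernel in Section~\ref{sec:rand}. Section~\ref{sec:lower} treats lower bounds and Section~\ref{sec:concl} open problems. All proofs are in the appendix.

\section{Preliminaries}\label{sec:prelim}

Graphs and digraphs are finite and simple, and a path may consist of one vertex. Let~$D$ be a graph or digraph with vertex set~$V$, and let~$A,B\subseteq V$. An \emph{$(A,B)$-separator} is a vertex set that meets every path from~$A$ to~$B$; it may intersect~$A\cup B$. By Menger's theorem its minimum size~$\kappa_D(A,B)$ is the maximum number of vertex-disjoint paths from~$A$ to~$B$. If this number equals both~$|A|$ and~$|B|$, then~$A$ is \emph{linked onto}~$B$. For an $(A,B)$-separator~$C$, let~$L(C)$ be the set of vertices reachable from~$A\setminus C$ in~$D-C$. A \emph{closest} separator is a minimum one for which~$|L(C)|$ is smallest.

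For a fixed set~$S\subseteq V$, the function~$r(J):=\kappa_D(S,J)$ is the rank function of a matroid on~$V$, called a strict \emph{gammoid}~\cite{Mason}. Given subspaces~$(P_v)_{v\in V}$ of a vector space, we write~$P(J):=\sum_{v\in J}P_v$.

\begin{proposition}[{\cite[Corollary 1.4]{KK}}]\label{prop:rep}
Given a digraph~$D$, a set~$S\subseteq V$ and a rational~$\delta>0$, one can deterministically compute a prime~$p$, an integer~$b\ge1$ and subspaces~$(P_v)_{v\in V}$ over~$\mathbb{F}_p$ such that $|\dim P(J)-b\cdot r(J)|\le\delta b$ for all~$J\subseteq V$. The prime and the running time are polynomial in the input size and~$1/\delta$.
\end{proposition}

For a linear space~$\B$ of matrices and a subspace~$U$ of their domain, let~$\B(U)$ be the sum of the images of~$U$ under the members of~$\B$.

\begin{proposition}[{\cite[Theorem 1.5 and Corollary 1.7]{IQS}}]\label{prop:shrunk}
Given a spanning set of a matrix space~$\B$ over~$\mathbb{F}_p$, a subspace~$U$ maximizing $\dim U-\dim\B(U)$ can be computed in deterministic polynomial time.
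\end{proposition}

The result is stated in~\cite{IQS} for square matrices. Rectangular ones can be padded with zeros, which only shifts the maximum by the number of added columns.

\begin{proposition}[\cite{GG}]\label{prop:super}
In time polynomial in~$m$ one can construct a \emph{superconcentrator} with~$\BigO(m)$ vertices and arcs: a digraph with~$m$ input vertices and~$m$ other output vertices, in which every set of inputs is linked onto every equally large set of outputs.
\end{proposition}

\section{Covering separators by subspace labelings}\label{sec:cover}

Let~$D$ be a digraph on~$V$ with disjoint nonempty sets~$S$ of \emph{sources} and~$T$ of \emph{sinks}. We assume that no arc enters~$S$ and no arc leaves~$T$. Fix subspaces~$(P_v)_{v\in V}$ of a finite-dimensional space over~$\mathbb{F}_p$.

\begin{definition}
A \emph{labeling}~$Y$ gives each vertex~$v$ a subspace~$Y_v$ with $P_v\subseteq Y_v\subseteq P(V)$. We put
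\[
Y_v^+:=Y_v+\sum_{(u,v)\in E(D)}Y_u
\qquad\text{and}\qquad
h(v):=\dim Y_v^+-\dim Y_v,
\]
and call~$h(v)$ the \emph{height} of~$v$. The \emph{cost} of~$Y$ is
\[
\Phi(Y):=\sum_{v\in V}h(v)+\sum_{t\in T}\dim Y_t .
\]
A labeling is \emph{optimal} if it minimizes~$\Phi(Y)$ and, subject to this,~$\sum_{v\in V}\dim Y_v$.
\end{definition}

The definition does not mention any particular pair~$(A,B)$. Nevertheless an optimal labeling respects all minimum separators. If we shrink the labels behind such a separator, then the cost rises on the separator, but at least as much is saved along the disjoint paths that lead from it to the sinks.

\begin{lemma}[Uncrossing lemma]\label{lem:uncross}
Let~$Y$ be an optimal labeling.
\begin{enumerate}
\item The heights sum to at most~$|T|\cdot\dim P(V)$.
\item Let~$C$ be a minimum $(A,B)$-separator with~$A\subseteq S$ and~$B\subseteq T$, and let~$F:=V\setminus L(C)$. Then~$Y_v\subseteq P(F)$ for all~$v\in F$.
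\end{enumerate}
\end{lemma}

Finding an optimal labeling is a weighted optimization problem over subrepresentations of a quiver. Such problems are known to reduce to Proposition~\ref{prop:shrunk}~\cite{Huszar,IOS}; the appendix spells out the reduction for our case.

\begin{lemma}\label{lem:compute}
An optimal labeling can be computed in deterministic polynomial time.
\end{lemma}

The link to gammoids is the following property of closest separators, which is essentially due to Kratsch and Wahlstr\"om~\cite{KW20}.

\begin{lemma}\label{lem:closest}
Let~$C$ be a closest $(A,B)$-separator with~$A\subseteq S$ and~$B\subseteq T$, and let~$F:=V\setminus L(C)$. Then~$r(F\cup\{u\})>r(F)$ for all~$u\in L(C)$.
\end{lemma}

Now let the~$P_v$ represent the gammoid. A vertex of~$C\setminus S$ has its label inside~$P(F)$, while one of its in-neighbors does not. Hence it has positive height, and counting gives the theorem.

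\begin{theorem}\label{thm:cover}
Given any digraph~$D$ and sets~$S,T\subseteq V(D)$, one can compute in deterministic polynomial time a set~$Z$ of at most~$|S|\cdot|T|$ vertices such that $Z\cup S\cup T$ contains a minimum $(A,B)$-separator for all~$A\subseteq S$ and~$B\subseteq T$.
\end{theorem}

\section{Quadratic kernelization for (BIP~$\cap$~$\gtw$)-OCT}\label{sec:kernel}

Let~$(G,X,\ell)$ be an instance in which~$G-X$ is bipartite. We assume~$0\le\ell<k$, since the answer is clear otherwise. We translate the instance into a separation problem, reduce that problem, and translate back.

\begin{definition}
A \emph{network} is an undirected graph~$N$ that contains~$X\times\{0,1\}$ as an independent set. These~$2k$ vertices are its \emph{terminals}, and all others are \emph{inner}. For disjoint terminal sets~$A$ and~$B$, separators and the value~$\kappa_N(A,B)$ are taken after deleting the terminals outside~$A\cup B$. Two networks are \emph{equivalent} if they agree on all these values.
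\end{definition}

The digraph~$D_N$ of a network has two opposite arcs for each edge between inner vertices. Each terminal is replaced by a source with arcs to its neighbors and a sink with arcs from its neighbors. Reading~$A$ as sources and~$B$ as sinks, $N$ and~$D_N$ have the same minimum $(A,B)$-separators.

A \emph{partial coloring}~$c$ consists of a set~$X_c\subseteq X$ and a proper coloring of~$G[X\setminus X_c]$ with colors~$0$ and~$1$. We put
\begin{gather*}
A_c:=\{(x,1-c(x))\mid x\in X\setminus X_c\},\qquad
B_c:=\{(x,c(x))\mid x\in X\setminus X_c\},\\
\val(N):=\min_c\bigl(|X_c|+\kappa_N(A_c,B_c)\bigr).
\end{gather*}
Fix a proper coloring~$\chi$ of~$G-X$ with colors~$0$ and~$1$. The network~$N_G$ arises from~$G-X$ by adding the terminals and joining~$(x,i)$ to all neighbors~$v\notin X$ of~$x$ with~$\chi(v)=i$. This construction and the next lemma go back to~\cite{RSV}.

\begin{lemma}\label{lem:value}
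We have~$\oct(G)=\val(N_G)$. Moreover, let~$X^*$ be a minimum odd cycle transversal. Then the restriction to~$X\setminus X^*$ of any proper $2$-coloring of~$G-X^*$ attains the minimum in~$\val(N_G)$.
\end{lemma}

Apply Theorem~\ref{thm:cover} to the digraph of~$N_G$, and let~$Z$ be the resulting set of at most~$4k^2$ inner vertices. The \emph{torso}~$N^\circ$ is built on~$Z$ and the terminals. We join two of these vertices if, in~$N_G$, they are adjacent or have neighbors in a common component of~$G-X-Z$. We then subdivide each edge between two terminals.

\begin{lemma}\label{lem:torso}
The network~$N^\circ$ has~$\BigO(k^2)$ vertices and is equivalent to~$N_G$.
\end{lemma}

Next we turn to the edges. A basis of the in-neighborhood of a vertex in a suitable gammoid can stand in for the whole in-neighborhood, which bounds the degrees.

\begin{lemma}\label{lem:degree}
Every network has an equivalent spanning subgraph of maximum degree at most~$4k+2$, which can be found in polynomial time.
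\end{lemma}

In particular~$\BigO(k^2)$ edges suffice at the terminals. For the other edges we use the structure of~$G-X$, for the only time. Let~$\nabla\ge1$ be such that every minor~$H$ of~$G-X$ has at most~$\nabla\cdot|V(H)|$ edges. Then few components of~$G-X-Z$ are needed, and each can be replaced by a superconcentrator.

\begin{lemma}\label{lem:sparse}
In polynomial time, and without knowing~$\nabla$, one can compute a network with~$\BigO(\nabla^2k^2)$ vertices and edges that is equivalent to~$N_G$.
\end{lemma}

There are two ways back to \OCT. Subdividing the edges of a network preserves its value, but spends a vertex on each edge. A bipartite double cover avoids this expense and doubles the value.

\begin{lemma}\label{lem:back}
Let~$N$ be a network with~$n$ vertices and~$m$ edges, of which~$m_0$ have a terminal end. In polynomial time one can construct
\begin{enumerate}
\item a graph~$G'$ with~$\BigO(n+m+k^2)$ vertices and edges such that~$\oct(G')=\val(N)$;
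\item a graph~$G''$ with~$\BigO(n+m_0)$ vertices and~$\BigO(m+k^2)$ edges such that $\oct(G'')=2\val(N)$, together with an odd cycle transversal~$X''$ of size~$2k$.
\end{enumerate}
\end{lemma}

Combining the lemmas gives the two deterministic kernels.

\begin{theorem}\label{thm:tw}
For every~$w\ge1$, the problem \biptwoct has a deterministic kernel with~$\BigO(w^2k^2)$ vertices and edges, whose running time does not depend on~$w$. If~$G-X$ is bipartite and excludes a fixed minor, then the same algorithm returns an equivalent instance with~$\BigO(k^2)$ vertices and edges.
\end{theorem}

\begin{theorem}\label{thm:bip}
The problem \bipoct has a deterministic kernel with~$\BigO(k^2)$ vertices and~$\BigO(k^3)$ edges. Unless it decides the instance, its output has parameter~$2k$ and budget~$2\ell$.
\end{theorem}

\section{Subcubic kernelization for (BIP)-OCT}\label{sec:rand}

Lemmas~\ref{lem:torso} and~\ref{lem:degree} leave a network with~$\BigO(k^3)$ edges. To go below this number we compute an optimal labeling once more, now from a random representation over a small field. Only~$\BigO(k^{3/2})$ vertices have height above~$\sqrt k$, so we can afford to list their edges.

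For the remaining edges we use that the network is undirected. Adjacent vertices of small height have labels of nearly equal dimension. By intersecting the labels with a random chain of subspaces, we pick one vector per vertex so that every neighborhood spans only~$\BigO(\sqrt k)$ dimensions. Each edge then yields a short linear equation. Since there are~$\BigO(k^2)$ unknowns, $\BigO(k^2)$ of these equations imply all others, and they suffice to verify a separator.

\begin{lemma}\label{lem:circuit}
Given an instance of \bipoct, one can construct in randomized polynomial time a Boolean circuit of size~$\BigO(k^{5/2}\log^2k)$. For a \no-instance the circuit is never satisfiable. For a \yes-instance it is satisfiable with probability at least~$0.99$.
\end{lemma}

\begin{theorem}\label{thm:rand}
The problem \bipoct has a randomized kernel with~$\BigO(k^{5/2}\log^2k)$ vertices and edges. It maps every \no-instance to a \no-instance, and every \yes-instance to a \yes-instance with probability at least~$0.99$.
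\end{theorem}

\subsubsection{Finding the deletion set.}
If no set~$X$ is supplied, we can compute one with the $\BigO(\log n)$-approximation for \OCT of Garg, Vazirani and Yannakakis~\cite{GVY}. As in~\cite{KW14} we may assume that~$\log n\le\ell$. One round of kernelization then brings~$\log n$ down to~$\BigO(\log\ell)$.

\begin{corollary}\label{cor:ell}
The problem \loct has a deterministic kernel with~$\BigO(\ell^2\log^2\ell)$ vertices and~$\BigO(\ell^3\log^3\ell)$ edges. It has a randomized kernel with~$\BigO(\ell^{5/2}\log^{9/2}\ell)$ vertices and edges, with one-sided error as in Theorem~\ref{thm:rand}.
\end{corollary}

\section{Matching lower bounds}\label{sec:lower}

For fixed~$w$ the kernel of Theorem~\ref{thm:tw} can be written with~$\BigO(k^2\log k)$ bits. The following statements show that its exponent, and the order of the bound in Theorem~\ref{thm:cover}, cannot be improved. We claim no novelty for them: the first is immediate from~\cite{DvM}, and quadratic lower bounds of the second kind appear in~\cite{BK,HLW}.

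\begin{theorem}\label{thm:lower}
\begin{enumerate}
\item Let~$w\ge1$ and~$\varepsilon>0$. Unless \containment, the problem \biptwoct has no deterministic kernel with~$\BigO(k^{2-\varepsilon})$ bits. The same holds for \bipoct, and for \loct with~$\ell$ in place of~$k$.
\item For all values of~$|S|$ and~$|T|$ there is a digraph in which the set~$Z$ of Theorem~\ref{thm:cover} needs at least $\lfloor|S|/2\rfloor\cdot\lfloor|T|/2\rfloor$ vertices.
\end{enumerate}
\end{theorem}

\section{Conclusion}\label{sec:concl}

For \OCT parameterized by the deletion distance to bipartite graphs of bounded treewidth, the best exponent of the kernel size is two, unless \containment. Quadratically many vertices suffice without any assumption on the treewidth.

The main remaining question is whether \bipoct, and hence \loct, has a kernel with~$k^{2+o(1)}$ bits. Our exponent~$5/2$ comes from the edges between vertices of very different heights, which we can neither list cheaply nor express by short equations. It would also be interesting to derandomize Theorem~\ref{thm:rand}. Proposition~\ref{prop:rep} does not do this directly, since its scale~$b$ would enter the size of the equations.

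\appendix

\section{Proofs for Section~\ref{sec:cover}}

\subsection{Proof of Lemma~\ref{lem:uncross}}

The labeling that gives~$P(V)$ to every vertex has cost~$|T|\cdot\dim P(V)$. This proves the first part.

For the second part put~$W:=P(F)$ and~$R:=F\setminus C$. Note that~$B\subseteq F$, and that no arc leads from~$L(C)$ to~$R$. Define~$Y'_v:=Y_v\cap W$ for~$v\in F$ and~$Y'_v:=Y_v$ otherwise. This is a labeling, because~$P_v\subseteq W$ for~$v\in F$. Let~$h'$ be its height function. For a subspace~$U$ let
\[
e(U):=\dim U-\dim(U\cap W)=\dim(U+W)-\dim W .
\]
The function~$e$ is nonnegative and monotone under inclusion.

We have~$(Y')^+_v\subseteq Y^+_v$ for all~$v$. For~$v\in R$ we even have~$(Y')^+_v\subseteq Y^+_v\cap W$, since~$v$ and its in-neighbors lie in~$F$. Therefore
\[
h'(v)-h(v)\le
\begin{cases}
0 & \text{if } v\in L(C),\\
e(Y_v) & \text{if } v\in C,\\
e(Y_v)-e(Y^+_v) & \text{if } v\in R.
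\end{cases}
\]
The term~$\dim Y_t$ of the cost drops by~$e(Y_t)$ for~$t\in B$, and does not rise for any other sink. Hence
\begin{equation}\label{eq:change}
\Phi(Y')-\Phi(Y)\le\sum_{v\in C}e(Y_v)-\sum_{v\in R}\bigl(e(Y^+_v)-e(Y_v)\bigr)-\sum_{t\in B}e(Y_t),
\end{equation}
and all terms in the three sums are nonnegative.

As~$C$ is minimum, there are~$|C|$ disjoint paths from~$A$ to~$B$, each meeting~$C$ exactly once. Let~$v_0,\dots,v_q$ be the part of such a path from~$v_0\in C$ to~$v_q\in B$. The vertices~$v_1,\dots,v_q$ lie in~$R$, for otherwise~$v_q$ would be in~$L(C)$. From~$Y_{v_{i-1}}\subseteq Y^+_{v_i}$ we get
\[
e(Y_{v_0})-e(Y_{v_q})=\sum_{i=1}^q\bigl(e(Y_{v_{i-1}})-e(Y_{v_i})\bigr)\le\sum_{i=1}^q\bigl(e(Y^+_{v_i})-e(Y_{v_i})\bigr).
\]
Summing over the disjoint paths shows that the right side of~\eqref{eq:change} is at most zero. Since~$Y$ is optimal and~$Y'_v\subseteq Y_v$ for all~$v$, it follows that~$Y'=Y$. \qed

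\subsection{Proof of Lemma~\ref{lem:compute}}

Let~$M:=|V|\cdot\dim P(V)+1$. The optimal labelings are the minimizers of $\Psi(Y):=M\Phi(Y)+\sum_v\dim Y_v$, and
\[
\Psi(Y)=M\sum_{v\in V}\dim Y^+_v-(M-1)\sum_{u\notin T}\dim Y_u+\sum_{t\in T}\dim Y_t .
\]
Shrinking the label of a sink lowers~$\Psi$, so we only consider labelings with~$Y_t=P_t$ for~$t\in T$. Let~$P^+_v:=P_v+\sum_{(u,v)\in E(D)}P_u$, and consider linear maps
\[
\bigoplus_{u\notin T}\bigl(P(V)/P_u\bigr)^{M-1}\longrightarrow\bigoplus_{v\in V}\bigl(P(V)/P^+_v\bigr)^{M}.
\]
Take one summand~$P(V)/P_u$ on the left and one summand~$P(V)/P_v^+$ on the right, where~$u=v$ or~$(u,v)$ is an arc. As~$P_u\subseteq P^+_v$, there is a quotient map between them, which we extend by zero on all other summands. Let~$\B$ be the span of all maps obtained in this way.

A labeling~$Y$ defines the subspace~$U_Y:=\bigoplus_{u\notin T}(Y_u/P_u)^{M-1}$, and we have $\B(U_Y)=\bigoplus_v(Y^+_v/P^+_v)^M$. So $\dim U_Y-\dim\B(U_Y)$ equals~$-\Psi(Y)$ plus a constant.

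Conversely, let~$U$ be any subspace of the domain. Define~$Y$ by letting~$Y_u/P_u$ be the sum of the projections of~$U$ to the~$M-1$ summands that belong to~$u$. Then~$U\subseteq U_Y$ and~$\B(U)=\B(U_Y)$. Hence the subspace found by Proposition~\ref{prop:shrunk} yields an optimal labeling. The dimensions and the number of maps are polynomial in the input size. \qed

\subsection{Proof of Lemma~\ref{lem:closest}}

No arc enters~$S$, so~$S\setminus A\subseteq F$ and no path starting in~$A$ meets~$S\setminus A$. The set~$C\cup(S\setminus A)$ separates~$S$ from~$F$, hence~$r(F)\le|C|+|S\setminus A|$.

Suppose that some $(S,F\cup\{u\})$-separator also has at most~$|C|+|S\setminus A|$ vertices. It contains~$S\setminus A$. Removing these vertices leaves an $(A,F\cup\{u\})$-separator~$C'$ with~$|C'|\le|C|$. Since~$B\subseteq F$, this is a minimum $(A,B)$-separator, and~$L(C')\subseteq L(C)\setminus\{u\}$. This contradicts that~$C$ is closest. \qed

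\subsection{Proof of Theorem~\ref{thm:cover}}

If~$S$ or~$T$ is empty, take~$Z=\emptyset$. Otherwise give each vertex of~$S$ a new private in-neighbor and each vertex of~$T$ a new private out-neighbor, and use the new vertices as sources and sinks. This preserves the sizes of minimum separators, and in a separator a new vertex can be exchanged for its only neighbor. So we may work under the assumptions of Section~\ref{sec:cover}.

Apply Proposition~\ref{prop:rep} with~$\delta:=1/(6|S||T|)$, and compute an optimal labeling~$Y$ by Lemma~\ref{lem:compute}. Let~$Z$ be the set of vertices outside~$S\cup T$ of height at least~$(1-2\delta)b$. We have~$\dim P(V)\le(|S|+\delta)b$, so the first part of Lemma~\ref{lem:uncross} gives
\[
|Z|\le\frac{|T|(|S|+\delta)}{1-2\delta}<|S||T|+1 .
\]
The last inequality holds because~$\delta(|T|+2|S||T|+2)<1$.

Let~$C$ be a closest $(A,B)$-separator, let~$F:=V\setminus L(C)$, and let~$v\in C\setminus(S\cup T)$. Since~$C$ is minimum, $v$ has an in-neighbor~$u\in L(C)$. Then~$P_u\subseteq Y^+_v$, whereas~$Y_v\subseteq P(F)$ by Lemma~\ref{lem:uncross}. With Lemma~\ref{lem:closest} we obtain
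\begin{align*}
h(v)&\ge\dim\bigl(Y^+_v+P(F)\bigr)-\dim P(F)\\
&\ge\dim P(F\cup\{u\})-\dim P(F)\ge(1-2\delta)b .
\end{align*}
Thus~$C\subseteq Z\cup S\cup T$. \qed

\section{Proofs for Section~\ref{sec:kernel}}

\subsection{Proof of Lemma~\ref{lem:value}}

Let~$X^*$ be a minimum odd cycle transversal, let~$c^*$ be a proper $2$-coloring of~$G-X^*$, and let~$c$ be its restriction to~$X\setminus X^*$. On each component of~$G-X-X^*$ the colorings~$c^*$ and~$\chi$ agree everywhere or nowhere. They agree at neighbors of~$A_c$ and differ at neighbors of~$B_c$. So~$X^*\setminus X$ is an $(A_c,B_c)$-separator, and $|X_c|+\kappa_{N_G}(A_c,B_c)\le\oct(G)$.

Conversely, let~$c$ be any partial coloring and~$C$ a minimum $(A_c,B_c)$-separator. Delete from~$G$ the set~$X_c$, the inner vertices in~$C$, and every~$x\in X$ that has a terminal in~$C$. These are at most~$|X_c|+|C|$ vertices. Flip~$\chi$ on the components of~$G-X-C$ that have a neighbor in~$B_c\setminus C$. None of them has a neighbor in~$A_c\setminus C$. Together with~$c$ this properly colors the remaining graph, so $\oct(G)\le|X_c|+\kappa_{N_G}(A_c,B_c)$. \qed

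\subsection{Proof of Lemma~\ref{lem:torso}}

There are at most~$2k+4k^2+\binom{2k}{2}$ vertices. Fix disjoint terminal sets~$A$ and~$B$. Disjoint paths from~$A$ to~$B$ in~$N_G$ become disjoint paths in~$N^\circ$ when we replace each passage through a component of~$G-X-Z$ by the corresponding edge or subdivided edge. Thus~$\kappa_{N^\circ}(A,B)\ge\kappa_{N_G}(A,B)$.

By the choice of~$Z$, the network~$N_G$ has a minimum $(A,B)$-separator~$C\subseteq Z\cup A\cup B$. A path from~$A$ to~$B$ in~$N^\circ$ that avoids~$C$ and the other terminals would expand to such a walk in~$N_G$. So~$C$ is also a separator in~$N^\circ$. \qed

\subsection{Proof of Lemma~\ref{lem:degree}}

Let~$D$ be a digraph with sources~$S$ and sinks~$T$ as in Section~\ref{sec:cover}. Call a deletion of arcs \emph{safe} if every~$A\subseteq S$ that was linked onto a set~$B\subseteq T$ remains linked onto it. Safe deletions preserve~$\kappa_D(A,B)$ for all~$A\subseteq S$ and~$B\subseteq T$.

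First let~$t$ be a sink with in-neighborhood~$Q$. Using flow computations, find a basis~$I$ of~$Q$ in the gammoid of~$D-t$ with sources~$S$. Then~$|I|\le|S|$. We claim that deleting the arcs from~$Q\setminus I$ to~$t$ is safe. Let~$A$ be linked onto~$B$, where we may assume~$t\in B$. Put~$J:=(S\setminus A)\cup(B\setminus\{t\})$. The given paths and the one-vertex paths on~$S\setminus A$ show that~$J\cup\{q\}$ is independent for some~$q\in Q\setminus J$. So~$J$ does not span~$Q$, and hence does not span~$I$. Therefore~$J\cup\{q'\}$ is independent for some~$q'\in I\setminus J$. Among the disjoint paths that witness this, those ending in~$S\setminus A$ are single vertices, so the others start in~$A$. Adding the arc~$(q',t)$ links~$A$ onto~$B$.

Now let~$v\notin S\cup T$. Split~$v$ into a new sink~$v^-$ that takes its incoming arcs and a new source~$v^+$ that takes its outgoing arcs. Reduce the in-degree of~$v^-$ to at most~$|S|+1$ as above, and merge the two vertices again. Suppose that~$A$ was linked onto~$B$ by paths that use~$v$. Then~$A\cup\{v^+\}$ was linked onto~$B\cup\{v^-\}$ in the split digraph, and it still is after the deletion. Merging~$v^-$ with~$v^+$ either concatenates two of these paths, or closes one of them into a cycle that we discard. In both cases~$A$ is linked onto~$B$, so this deletion is safe too.

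Apply these steps to all sinks and inner vertices of~$D_N$ in turn. Then do the same with the arcs reversed and the roles of sources and sinks exchanged. In the resulting digraph~$D'$ all in- and out-degrees are at most~$2k+1$. Let~$N'$ keep those edges of~$N$ for which at least one of the two corresponding arcs lies in~$D'$. Its degrees are at most~$4k+2$. Since~$D'\subseteq D_{N'}\subseteq D_N$, it is equivalent to~$N$. \qed

\subsection{Proof of Lemma~\ref{lem:sparse}}

For a component~$K$ of~$G-X-Z$, let~$Q_K$ be its set of neighbors in~$Z$. Go through the components, and \emph{select}~$K$ if~$Q_K$ contains a pair of vertices that is not contained in~$Q_{K'}$ for any~$K'$ selected before.

Contract each selected component into one vertex of such a pair, and delete the other components. This gives a minor of~$G-X$ on~$Z$ in which the chosen pairs are distinct edges. So at most~$\nabla|Z|$ components are selected. Contracting each of them to a vertex of its own instead gives a minor with at most~$(1+\nabla)|Z|$ vertices. Therefore
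\begin{equation}\label{eq:minor}
|E(G[Z])|+\sum_{K\text{ selected}}|Q_K|\le\nabla(1+\nabla)|Z| .
\end{equation}

Form a network~$N^\star$ from~$N^\circ$ as follows. Delete the edges inside~$Z$ that are not edges of~$G$. For each selected~$K$, add the underlying undirected graph of a superconcentrator with~$|Q_K|$ inputs (Proposition~\ref{prop:super}). Join each vertex of~$Q_K$ to an input and an output of its own.

We show that~$N^\star$ is equivalent to~$N_G$. Fix~$A$ and~$B$. A minimum separator~$C\subseteq Z\cup A\cup B$ of~$N_G$ is a separator of~$N^\star$. This follows as in Lemma~\ref{lem:torso}, because a passage through the superconcentrator of~$K$ can be replaced by a passage through~$K$.

For the other inequality take~$\kappa_{N^\circ}(A,B)$ disjoint paths in~$N^\circ$ and direct them from~$A$ to~$B$. Assign each deleted edge on these paths to a selected~$K$ for which~$Q_K$ contains both ends. The arcs assigned to~$K$ have distinct tails and distinct heads. Replace them by disjoint paths from the inputs of the tails to the outputs of the heads, together with the edges that attach these inputs and outputs. Every old vertex keeps its in- and out-degree, and every new vertex that is used has in- and out-degree one. So the result consists of the same number of disjoint paths from~$A$ to~$B$, and possibly some cycles. By Lemma~\ref{lem:torso} the equivalence follows.

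By~\eqref{eq:minor}, the network~$N^\star$ has~$\BigO(\nabla^2k^2)$ vertices and as many edges between inner vertices. After an application of Lemma~\ref{lem:degree}, at most~$2k(4k+2)$ edges have a terminal end. \qed

\subsection{Proof of Lemma~\ref{lem:back}}

\emph{First part.} Subdivide every edge of~$N$ that has no end in~$X\times\{0\}$. The new network is equivalent to~$N$, since subdivision does not affect disjoint paths. Obtain~$G'$ from it by merging~$(x,0)$ and~$(x,1)$ into~$x$, for each~$x\in X$, and adding the edges of~$G[X]$. Give color~$0$ to the old inner vertices and color~$1$ to the subdividing vertices. This is a proper coloring of~$G'-X$, for which~$N_{G'}$ is exactly the subdivided network. Lemma~\ref{lem:value} gives~$\oct(G')=\val(N)$.

\emph{Second part.} The graph~$G''$ has two vertices~$x',x''$ for each~$x\in X$, which form the set~$X''$. It also has two vertices~$v_0,v_1$ for each inner vertex~$v$, and a vertex~$y_e$ for each edge~$e$ with a terminal end. Its edges are the following.
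\begin{itemize}
\item For each edge of~$G[X]$, join both copies of one end to both copies of the other.
\item For each edge~$\{u,v\}$ between inner vertices, add~$\{u_0,v_1\}$ and~$\{u_1,v_0\}$.
\item For each edge~$e=\{(x,i),v\}$, join~$x'$ and~$x''$ to both~$v_i$ and~$y_e$, and join~$y_e$ to~$v_{1-i}$.
\end{itemize}
The size bounds are clear. Give~$v_j$ the color~$j$, and give~$y_e$ the color~$i$ if~$e=\{(x,i),v\}$. This properly colors~$G''-X''$. Let~$N''$ be the corresponding network of~$(G'',X'')$. For a partial coloring~$c$ of~$X$, let~$c''$ be the partial coloring of~$X''$ that treats both copies of each~$x$ as~$c$ treats~$x$. We claim that
\begin{equation}\label{eq:double}
\kappa_{N''}(A_{c''},B_{c''})=2\kappa_N(A_c,B_c).
\end{equation}
Paths between terminals of~$N''$ project to walks in~$N$. So taking both copies of each vertex of a separator in~$N$ gives a separator in~$N''$. Conversely, consider a path from~$A_c$ to~$B_c$ in~$N$ whose interior has only inner vertices. The interior lifts to two disjoint paths, which together use both copies of each of its vertices. For an end edge~$e=\{(x,i),v\}$, extend one of them from~$v_i$ to~$(x',i)$, and the other from~$v_{1-i}$ through~$y_e$ to~$(x'',i)$. Disjoint paths have disjoint lifts, which proves~\eqref{eq:double}.

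By~\eqref{eq:double} and Lemma~\ref{lem:value} we have~$\oct(G'')\le2\val(N)$. Now take a minimum odd cycle transversal of~$G''$ and a proper $2$-coloring of the rest. The vertices~$x'$ and~$x''$ are nonadjacent and have the same neighbors. If one of them is colored, then the other can be given the same color. So the transversal contains both or neither, and we may assume that the coloring restricts to some~$c''$. The second statement of Lemma~\ref{lem:value} and~\eqref{eq:double} give~$\oct(G'')\ge2\val(N)$. \qed

\subsection{Proofs of Theorems~\ref{thm:tw} and~\ref{thm:bip}}

Every network equivalent to~$N_G$ has value~$\oct(G)$, by Lemma~\ref{lem:value}.

For Theorem~\ref{thm:tw}, apply the first part of Lemma~\ref{lem:back} to the network of Lemma~\ref{lem:sparse}. This gives a graph~$G'$ with~$\BigO(\nabla^2k^2)$ vertices and edges and~$\oct(G')=\oct(G)$. Return~$(G',V(G'),\ell)$. If~$G-X$ has treewidth at most~$w$, then so does each of its minors~$H$, and hence~$|E(H)|\le w|V(H)|$. So we may take~$\nabla=w$. Graphs that exclude a fixed minor have bounded average degree, so in that case~$\nabla$ is a constant.

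For Theorem~\ref{thm:bip}, apply Lemma~\ref{lem:degree} to~$N^\circ$. The result has~$\BigO(k^2)$ vertices and~$\BigO(k^3)$ edges, of which~$\BigO(k^2)$ have a terminal end. Apply the second part of Lemma~\ref{lem:back} and return~$(G'',X'',2\ell)$. \qed

\section{Proofs for Section~\ref{sec:rand}}

\subsection{Proof of Lemma~\ref{lem:circuit}}

Let~$N$ be the result of applying Lemma~\ref{lem:degree} to~$N^\circ$. Let~$D:=D_N$, with vertex set~$V$, source set~$S$ and gammoid rank function~$r$. Put~$n:=|V|$, so that~$4k\le n=\BigO(k^2)$. Choose a prime~$p$ between~$1000n^2$ and~$2000n^2$.

\paragraph{The labeling.}
We use the standard random representation of a gammoid (cf.~\cite{Marx,Mason}), but over a field so small that it is only reliable on a few sets. Let~$\Omega$ be the~$V\times V$ matrix whose entry~$(u,v)$ is uniformly random in~$\mathbb{F}_p$ if~$(u,v)$ is an arc, and zero otherwise. The random entries are independent. If~$\mathrm{Id}-\Omega$ is singular, output an unsatisfiable circuit. Otherwise let~$P_v\subseteq\mathbb{F}_p^{S}$ be spanned by column~$v$ of~$(\mathrm{Id}-\Omega)^{-1}$, restricted to the rows in~$S$. We claim that for each fixed~$J\subseteq V$,
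\begin{equation}\label{eq:rank}
\Pr[\,\mathrm{Id}-\Omega\text{ is invertible and }\dim P(J)=r(J)\,]\ge1-2n/p .
\end{equation}
By Jacobi's identity, the minor of~$(\mathrm{Id}-\Omega)^{-1}$ with rows~$S'$ and columns~$J'$ vanishes if and only if the minor of~$\mathrm{Id}-\Omega$ with rows~$V\setminus J'$ and columns~$V\setminus S'$ does. View the latter as a polynomial in the entries of~$\Omega$. It has one monomial for each bijection~$V\setminus J'\to V\setminus S'$ that maps every vertex to itself or to an out-neighbor, and these monomials are distinct. Such a bijection exists exactly when~$S'$ is linked onto~$J'$. So~$\dim P(J)$ never exceeds~$r(J)$. Both this polynomial and~$\det(\mathrm{Id}-\Omega)$ have degree at most~$n$, and the determinant has constant term one. Now~\eqref{eq:rank} follows from the Schwartz--Zippel lemma, with~$J'$ a basis of~$J$ and~$S'\subseteq S$ linked onto it.

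Compute an optimal labeling~$Y$. By Lemma~\ref{lem:uncross} its heights sum to at most~$4k^2$. Let~$d:=\lceil\sqrt k\,\rceil$. Call a vertex of~$N$ \emph{light} if it is inner and has height at most~$d$, and \emph{heavy} otherwise. There are at most~$2k+4k^{3/2}$ heavy vertices, so~$\BigO(k^{5/2})$ edges have a heavy end.

\paragraph{The equations.}
Choose independent uniformly random linear forms $\varphi_1,\dots,\varphi_{2k}$ on~$\mathbb{F}_p^S$, and let~$\Pi_j$ be the common kernel of the first~$j$ of them. Call a subspace~$U$ \emph{regular} if the first~$\dim U$ forms are linearly independent on~$U$. In that case $\dim(U\cap\Pi_j)=\max\{0,\dim U-j\}$ for all~$j$. By the Schwartz--Zippel lemma, a fixed subspace fails to be regular with probability at most~$2k/p\le n/p$. If some~$Y^+_v$ is not regular, output an unsatisfiable circuit.

For each light vertex~$u$ with~$Y_u\ne0$, choose a nonzero vector
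\[
a_u\in Y_u\cap\Pi_{\dim Y_u-1}.
\]
It exists because~$\Pi_j$ has codimension at most~$j$. If~$Y_u=0$, put~$a_u:=0$. Let~$u$ and~$v$ be adjacent light vertices. Then~$D$ has both arcs between them, so~$Y_u\subseteq Y^+_v$ and~$Y_v\subseteq Y^+_u$. It follows that
\[
\dim Y_u\ge\dim Y^+_u-d\ge\dim Y_v-d\ge\dim Y^+_v-2d .
\]
Thus~$a_u\in Y^+_v\cap\Pi_j$ for~$j:=\max\{0,\dim Y^+_v-2d-1\}$. This space depends only on~$v$ and has dimension at most~$2d+1$. So each light~$v$ has a set~$I_v$ of at most~$2d+1$ light neighbors whose vectors span the vectors of all its light neighbors.

Introduce an unknown~$z_u\in\mathbb{F}_p$ for each light vertex~$u$. For each ordered pair~$(u,v)$ of adjacent light vertices, write $a_u=\sum_{y\in I_v}\alpha^{uv}_y a_y$ and form the equation
\begin{equation}\label{eq:edge}
z_u=\sum_{y\in I_v}\alpha^{uv}_y z_y .
\end{equation}
Let~$\mathcal{E}$ be a maximal linearly independent subfamily of these homogeneous equations. It has at most~$n$ members, and each of its solutions satisfies all equations~\eqref{eq:edge}.

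\paragraph{The circuit.}
The input of the circuit encodes a set~$X_c\subseteq X$, a map~$c\colon X\setminus X_c\to\{0,1\}$, a partition~$(L,C,R)$ of~$V(N)$, and values for the unknowns. The circuit checks the following conditions.
\begin{enumerate}
\item The map~$c$ properly colors~$G[X\setminus X_c]$, and $A_c\cap R=B_c\cap L=\emptyset$.
\item We have $|X_c|+|C\setminus(X_c\times\{0,1\})|\le\ell$.
\item No edge with a heavy end joins~$L$ to~$R$.
\item The values satisfy~$\mathcal{E}$.
\item We have~$z_u\ne0$ for all light~$u\in L$, and~$z_y=0$ for all light~$v\in R$ and~$y\in I_v$.
\end{enumerate}
The first three conditions take~$\BigO(k^{5/2})$ gates of bounded fan-in. The last two take~$\BigO(nd)$ operations in~$\mathbb{F}_p$, each with~$\BigO(\log^2k)$ gates. This gives the size bound.

\paragraph{Soundness.}
Suppose that the circuit accepts an input. If a light~$u\in L$ were adjacent to a light~$v\in R$, then~\eqref{eq:edge} would hold with a nonzero left side and a zero right side. So no edge of~$N$ joins~$L$ to~$R$. Hence~$C\setminus(X_c\times\{0,1\})$ is an $(A_c,B_c)$-separator, and~$\oct(G)=\val(N)\le\ell$. This holds for all outcomes of the random choices.

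\paragraph{Completeness.}
Suppose that~$\oct(G)\le\ell$. Before the random choices are made, fix a partial coloring~$c$ that attains~$\val(N)$ and a closest $(A_c,B_c)$-separator~$C_0$ in~$D$. Put~$F:=V\setminus L(C_0)$. Consider the event that
\begin{itemize}
\item $\mathrm{Id}-\Omega$ is invertible,
\item $\dim P(J)=r(J)$ for~$J=F$ and for~$J=F\cup\{u\}$ with~$u\in L(C_0)$, and
\item the spaces~$Y^+_v$ and~$Y_v\cap P(F)$ are regular for all~$v\in V$.
\end{itemize}
The forms~$\varphi_i$ are independent of these spaces. So by~\eqref{eq:rank} the event fails with probability at most $(n+1)\cdot2n/p+2n\cdot n/p<0.01$. Assume that it holds.

Let~$u\in L(C_0)$ be light. By Lemma~\ref{lem:closest} we have~$P_u\not\subseteq P(F)$, so~$Y_u\cap P(F)$ has dimension at most~$\dim Y_u-1$. Being regular, it meets~$\Pi_{\dim Y_u-1}$ only in zero. Hence~$a_u\notin P(F)$. A uniformly random linear form that vanishes on~$P(F)$ therefore vanishes on~$a_u$ with probability~$1/p$. As~$p>n$, some form~$\gamma$ vanishes on~$P(F)$ and on none of these vectors.

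Put~$z_u:=\gamma(a_u)$ for all light~$u$. These values satisfy~\eqref{eq:edge} by linearity. They are nonzero on~$L(C_0)$. They are zero on~$F$, because there~$a_u\in Y_u\subseteq P(F)$ by Lemma~\ref{lem:uncross}.

View~$C_0$ as a subset of~$V(N)$ and put~$C:=C_0\cup(X_c\times\{0,1\})$. Let~$L$ be the set of vertices reachable from~$A_c\setminus C$ in~$N-C$, and let~$R$ be the rest of~$N-C$. The first three conditions hold by construction. The sets~$L$ and~$L(C_0)$ have the same inner vertices, and no vertex of~$R$ has a neighbor in~$L$. So the last condition holds as well, and the circuit accepts. \qed

\subsection{Proof of Theorem~\ref{thm:rand}}

For a graph~$H$, let~$H^\triangle$ arise by adding, for each edge, a new vertex adjacent to its two ends. Then~$\oct(H^\triangle)$ is the vertex cover number of~$H$. Indeed, deleting a vertex cover of~$H$ from~$H^\triangle$ leaves a forest. Conversely, an odd cycle transversal meets each new triangle, and it becomes a vertex cover when each new vertex in it is exchanged for a neighbor.

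Convert the circuit of Lemma~\ref{lem:circuit} into a $3$-CNF formula with one variable per input and gate. Convert the formula into an instance~$(H,\ell')$ of \textsc{Vertex Cover} by the reduction with one edge per variable and one triangle per clause~\cite{GJ}. Return~$(H^\triangle,V(H),\ell')$. Each step increases the size by a constant factor, and the output is a \yes-instance exactly when the circuit is satisfiable. \qed

\subsection{Proof of Corollary~\ref{cor:ell}}

Let~$G$ have~$n$ vertices. If~$\ell\le\log n$, the algorithm of~\cite{RSV} decides the instance in polynomial time. Otherwise the approximation algorithm of~\cite{GVY} either shows that~$\oct(G)>\ell$ or finds an odd cycle transversal of size~$\BigO(\ell\log n)=\BigO(\ell^2)$. Theorem~\ref{thm:bip} then gives an equivalent instance with budget~$2\ell$ and~$\BigO(\ell^4)$ vertices. On this instance the approximation algorithm either shows that the answer is \no or finds an odd cycle transversal of size~$\BigO(\ell\log\ell)$. Apply Theorem~\ref{thm:bip} or Theorem~\ref{thm:rand} with this set. \qed

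\section{Proof of Theorem~\ref{thm:lower}}

Dell and van Melkebeek~\cite{DvM} show that, unless \containment, no polynomial-time algorithm maps instances of \textsc{Vertex Cover} on~$n$ vertices to equivalent instances of any language with~$\BigO(n^{2-\varepsilon})$ bits. An instance~$(H,\ell)$ with~$n$ vertices and~$\ell\le n$ is equivalent to~$(H^\triangle,V(H),\ell)$, by the proof of Theorem~\ref{thm:rand}. Here~$H^\triangle-V(H)$ has no edges, and~$\ell\le k=n$. This proves the first part for all three problems.

For the second part choose~$\lfloor|S|/2\rfloor$ disjoint pairs of sources and~$\lfloor|T|/2\rfloor$ disjoint pairs of sinks. For each source pair~$A$ and each sink pair~$B$, add a vertex with arcs from both vertices of~$A$ and to both vertices of~$B$. This vertex is the only minimum $(A,B)$-separator, so it must lie in~$Z$. \qed

\end{document}
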